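\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremstar}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
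\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hod}{Hod}
\DeclareMathOperator{\New}{New}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{On the halo conjecture for Hilbert modular forms at inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the spectral halo conjecture for self-dual Hilbert modular
forms at large unramified primes of residue degree two, and in
particular over real quadratic fields at large inert primes. On a
region near the boundary of weight space that contains all classical
weights of large conductor, the slopes are proportional to the
valuation of the weight coordinate, and the ratios are generated from
a finite set by two arithmetic progressions. In any residue degree, we
show that the ratios lie within a bounded distance of an explicit
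sequence.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{PX}, Pottharst and Xiao showed that the validity of the parity
conjecture does not change along a finite-slope family. To apply this
to Hilbert modular forms one needs every component of the eigenvariety
to reach parallel weight two, and they conjectured that this happens
because slopes become small near the boundary of weight space. Behind
their conjecture stands a much more precise one, the \emph{halo
conjecture}, which goes back to Coleman--Mazur \cite{CM} and
Buzzard--Kilford \cite{BK}. It predicts that near the boundary the
slopes are proportional to the valuation of the weight coordinate, with
ratios organized into arithmetic progressions.

Liu, Wan and Xiao \cite{LWX} proved the halo conjecture for definite
quaternion algebras over $\QQ$. For a totally real field in which $p$
\emph{splits completely}, their method was extended by Johansson--Newton
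\cite{JN2}, who deduced the application to parity, and by Ren--Zhao
\cite{RZ}. At an inert prime, the shape of the slopes was conjectured by
Birkbeck \cite{Bi} on the basis of computations over real quadratic
fields, and a lower bound for the Newton polygon is proved in
\cite{JN1}. The method of \cite{LWX} stops there: it needs the Newton
polygon to touch its lower bound, and at an inert prime nothing forces
this. The purpose of this paper is to prove the conjecture at large
primes of residue degree two.

We state the results precisely. Let $F$ be a totally real field, and let
$\gp\mid p$ be a prime such that $F_\gp/\QQ_p$ is unramified of degree
$d$, with ring of integers $\calO$ and residue field $\FF_q$. Let $D/F$
be a totally definite quaternion algebra split at $\gp$. We consider
forms on $D^\times/F^\times$ of a fixed, sufficiently small level away
from $\gp$, which are overconvergent at $\gp$ and of weight two at any
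other prime above $p$. Write $t$ for the class number at Iwahori level at
$\gp$. If $F$ is real quadratic, $p$ is inert, and $D$ is split at all
finite places, these are the forms that interpolate all finite-slope
Hilbert cusp forms of the given tame level and trivial central
character.

Let $k\supseteq\FF_q$ be a finite field, and let
$\sigma_i\colon\calO\to W(k)$, $i\in\ZZ/d$, be the embeddings. Let $L$ be
a local field, of characteristic $0$ or $p$, such that $\calO_L$ is a
$W(k)$-algebra. Let $T\neq0$ lie in its maximal ideal, and
\emph{normalize the valuation by $v(T)=1$}. We call a continuous
character $\kappa\colon\calO^\times\to\calO_L^\times$ a \emph{boundary
weight} if $v(p)\geq p$ and there are units $\ell_i$ such that
\[
\kappa(\exp pz)\equiv1+T\sum_i\ell_i\sigma_i(z)\pmod{T^2}
\qquad(z\in\calO).
\]
The requirement that all the $\ell_i$ be units is a generic one. Every
classical weight of conductor at least $p^3$ is a boundary weight (see
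\S\ref{S:Hilbert}). The \emph{slopes} $s_1\leq s_2\leq\cdots$ of $\kappa$
are the valuations of the eigenvalues of $U=U_\gp$ on overconvergent
forms of weight $\kappa$. In characteristic zero, the usual $p$-adic
slopes are thus $s_nv_p(T)$.

\begin{theoremstar}\label{T:A}
Let $d=2$ and $p>3400$. There are positive integers $M$ and $N$,
depending only on $p$ and $t$, with the following property. For every
boundary weight $\bar\kappa\colon\calO^\times\to k[\![T]\!]^\times$ there
is a multiset $\Sigma$ of $tqM^2$ rational numbers such that the slopes
of $\bar\kappa$, with multiplicity, are
\[
s+(p-1)M(l_0+l_1),\qquad s\in\Sigma,\quad l_0,l_1\in\ZZ_{\geq0}.
\]
Every boundary weight $\kappa$ with $v(p)\geq N$ and
$\kappa\equiv\bar\kappa\pmod{T^N}$ has the same slopes.
\end{theoremstar}

The congruence makes sense because $\calO_L/T^N$ is then a
$k[T]/T^N$-algebra. No hypothesis is made on residual Galois
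representations. In characteristic zero the theorem has the following
consequences.

\begin{theoremstar}\label{T:B}
Let $d=2$ and $p>3400$.

(1) Let $L_0/\QQ_p$ be finite, and let
$\kappa\colon\calO^\times\to\calO_{L_0}[\![T]\!]^\times$ be a family of
weights whose reduction is a boundary weight, for example the family of
parallel weights in a component of weight space. Over some annulus
$0<v_p(T)<\epsilon$, the spectral curve is a disjoint union of finite
flat covers $Z_s$, with $v_p(U)=s\,v_p(T)$ on $Z_s$. The numbers $s$,
counted with the degrees of the $Z_s$, form a multiset as in
Theorem~\ref{T:A}.

(2) For $m$ large, the slopes of a classical weight of conductor $p^m$
have the form given in Theorem~\ref{T:A}, where
$v_p(T)=1/(p^{m-2}(p-1))$. Only finitely many slope sequences occur as
the weight and $m$ vary.

(3) Every irreducible component of the eigenvariety contains classical
points of parallel weight two and arbitrarily small $p$-adic slope.
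\end{theoremstar}

Part (3) is the geometric input called for in \cite{PX}. The first half
of the proof of Theorem~\ref{T:A} works in any degree. Let
$w_1\leq w_2\leq\cdots$ be the \emph{Hodge slopes}
\[
(p-1)|a|+|m|,\qquad a\in\ZZ_{\geq0}^d,\quad m\in\{0,\dots,p-1\}^d,
\]
each repeated $t$ times, where $|\cdot|$ is the sum of the entries.

\begin{theoremstar}\label{T:C}
Let $d$ be arbitrary, and let $p$ be sufficiently large in terms of $d$.
There is a constant $c=c(p,d,t)$ such that $|s_n-w_n|\leq c$ for every
boundary weight and every $n$.
\end{theoremstar}

We do not prove periodicity when $d\geq3$. We also do not treat ramified
primes, weights for which some $\ell_i$ is not a unit, or small $p$; the
primes in Birkbeck's computations are too small for our argument.

The proof has two steps. The first replaces the touching argument of
\cite{LWX}. We show that the forms of low degree and the forms on which
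$U$ is small together span all forms, up to a factor $T^d$. This is a
local statement, proved with a Casimir operator in characteristic $p$.
Once a residual Hecke eigensystem is fixed, the Hodge slopes have long
gaps, and the local statement then bounds the Newton polygon from above.
In the second step we approximate $U$ modulo $T^{p^j}$ by an operator
with periodic slopes, for each $j$. If no approximation were good
enough, each scale $j$ would add to the distance between the Newton and
Hodge polygons. When $d=2$ all scales add the same amount, which
contradicts the upper bound.

The distribution modules and characteristic $p$ weights are those of
\cite{JN1}, and the estimate of Mahler coefficients is a variant of one
in \cite{LWX}. Over $\QQ_p$, localization at a residual representation
is used to sharpen halo estimates in \cite{LTXZ}. The idea of
controlling small elementary divisors by a determinant is familiar from
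L\"uck's approximation theorem \cite{Lu}.

The paper is organized as follows. In \S\ref{S:forms} we construct an
integral model for $U$. In \S\ref{S:weyl} we carry out the first step
and prove Theorem~\ref{T:C}. In \S\ref{S:period} we prove
Theorem~\ref{T:A}, and in \S\ref{S:Hilbert} we deduce Theorem~\ref{T:B}.

\section{Overconvergent forms near the boundary}\label{S:forms}

In this section we fix a boundary weight $\kappa$. The first subsection
recalls the definitions. The second constructs lattices $E'\subset E$
such that $U$ is an isomorphism $E\to E'$, and computes this isomorphism
modulo a fixed power of $T$. The last expresses the slopes in terms of
lengths of modules.

Throughout the paper we put
\[
h=p-1,\qquad e=d+1,\qquad R=\calO_L/T^e,
\]
and we assume $p\geq4e+3$. Note that $R$ is a $k$-algebra. We number the
embeddings so that $\sigma_i(z)\equiv z^{p^i}\pmod p$. Enlarging $k$ or
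$L$ does not change the slopes, and we do so freely.

\subsection{Definitions and conventions}

Let $G=D^\times/F^\times$, let $\calK^\gp$ be the level away from $\gp$,
and put $Y=G(F)\backslash G(\mathbf A_{F,f})/\calK^\gp$. This is a
compact space with a right action of $\PGL_2(F_\gp)$. That the level is
sufficiently small means that $\calK=\PGL_2(\calO)$ acts freely on $Y$.
Write
\[
n(b)=\mat1b01,\qquad \bar n(c)=\mat10c1,\qquad
\delta=\mat p001,\qquad\delta_b=n(b)\delta .
\]
The Iwahori subgroup $I\subset\calK$ consists of the elements
$\gamma=\gamma(\alpha,b,c)=\mat{\alpha+pbc}{b}{pc}{1}$ with
$\alpha\in\calO^\times$ and $b,c\in\calO$, and $t=\#Y/I$.

For an $I$-module $V$, let $S(V)$ be the space of functions
$f\colon Y\to V$ with $f(g\gamma)=\gamma^{-1}f(g)$. We fix
representatives of $Y/I$, which identify $S(V)$ with $V^t$. The functor
$S$ is exact, and carries an action of the algebra $\mathbf T$ of Hecke
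operators at the good primes away from $p$. If the action extends to the
monoid generated by $I$ and $\delta$, then $\mathbf T$ commutes with
\[
(Uf)(g)=\sum_{b\in\calO/p}\delta_bf(g\delta_b).
\]
This monoid acts on $\calO_L$-valued measures on $\calO$ by
\[
\int\phi\,d(\gamma\mu)=\int\kappa\bigl(\alpha^{-1}(1+pcz)^2\bigr)\,
\phi\Bigl(b+\frac{\alpha z}{1+pcz}\Bigr)d\mu,
\qquad
\int\phi\,d(\delta\mu)=\int\phi(pz)\,d\mu .
\]
Choose a $\ZZ_p$-basis of $\calO$, with coordinates $z^{(i)}$, and put
$[z]_X=\prod_i(1+X_i)^{z^{(i)}}$. The Amice transform
$\mu\mapsto\int[z]_X\,d\mu$ identifies measures with $\calO_L[\![X]\!]$.
The action extends to functions on the closed polydisc
$\{v(X_i)\geq\rho\}$ for $0<\rho<1$. On forms with these coefficients $U$
is compact, and its Fredholm series is independent of $\rho$
\cite[\S\S3.3, 4.1]{JN1}. This series defines the slopes of $\kappa$.

The open polydisc is the character group of $\calO$. We write $\oplus$
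for its group law, and $[\alpha]$ for the endomorphism defined by
$[z]_{[\alpha]X}=[\alpha z]_X$. Define new coordinates $x_i$ over $W(k)$
by
\[
\sum_i\sigma_i(z)x_i=\sum_iz^{(i)}\sum_{n=1}^{p-1}(-1)^{n-1}X_i^n/n .
\]
Modulo terms of degree at least $p$, the law $\oplus$ is addition,
$[\alpha]^*x_i=\sigma_i(\alpha)x_i$, and
$[z]_X=\exp\sum\sigma_i(z)x_i$. Moreover
$[p]^*x_i\equiv x_{i-1}^p\pmod p$.

Let $\xi$ be the point with $[z]_\xi=\kappa(\exp pz)^2$, and put
$T_i=x_i(\xi)$. Since $\kappa$ is a boundary weight, $v(T_i)=1$ for all
$i$. Modulo $T^e$, the character $[z]_\xi$ becomes
\[
\psi\colon\FF_q\to R^\times,\qquad\psi(z)=\exp\sum_iT_iz^{p^i}.
\]

\subsection{Two lattices}\label{SS:lattices}

\begin{notation}
Put
\[
y_i=x_i/T_i,\qquad u_i=(y_{i-1}^p-y_i)/T^e,\qquad u_i'=T^hu_i,
\]
and let $\calA$ be the $T$-adically complete $\calO_L$-algebra generated
by the $y_i$ and $u_i$. It is the ring of functions bounded by $1$ on a
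disjoint union $Z$ of $q$ polydiscs, of radius $|T|^e$ in the coordinates
$y$, centered at the points $(\sigma_i(z))_i$ with $z$ a Teichm\"uller
representative. Let $Z_0$ be the polydisc centered at $0$, and
$\calA_0=\calO_L\langle u\rangle$ the corresponding factor of $\calA$.

The elements $y^mu^a$, with $m\in\{0,\dots,h\}^d$ and
$a\in\ZZ_{\geq0}^d$, are an orthonormal basis of $\calA$. We give $y^mu^a$
the \emph{weight} $h|a|+|m|$. Let $\calB\subset\calA$ be the complete
module with basis $x^mu'^a$. Thus $\calB$ is obtained from $\calA$ by
multiplying each basis vector of weight $w$ by $T^w$.
\end{notation}

With the unit $\nu_i=T_{i-1}^p/(T^hT_i)$, we have
\begin{equation}\label{E:relation}
x_{i-1}^p=\nu_i\bigl(T_iT^eu_i'+T^hx_i\bigr).
\end{equation}
Hence $\calB$ is a ring containing $\calO_L[\![x]\!]$, and $\calB[1/T]$ is
the ring of functions on the polydisc $\{v(X_i)\geq(e+1)/p\}$. We have
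\[
\calA/T^e=\calW[u],\qquad\calB/T^e=\calW'[u'],
\]
where $\calW=R[y]/(y_{i-1}^p-y_i)$ is the ring of functions $\FF_q\to R$,
via $y_i=z^{p^i}$, and $\calW'=R[x]/(x_i^p)$ is the group ring of
$\calO/p$, with basis the $[b]_X$.

\begin{lemma}\label{L:iwahori}
Let $\partial_m$ be $(1+X)^m$ times the $m$-th Hasse derivative in $X$.
The group $I$ acts on $\calA$, and $\gamma=\gamma(\alpha,b,c)$ acts by
\begin{equation}\label{E:action}
(\gamma f)(X)=\kappa(\alpha)^{-1}[b]_X\sum_{m\in\ZZ_{\geq0}^d}
\Psi_m(X)\,(\partial_mf)\bigl([\alpha]X\oplus[c]\xi\bigr),
\end{equation}
where $\Psi_0=1$ and the $m$-th term maps $\calA$ into $T^{e|m|}\calA$.
The substitution $X\mapsto[\alpha]X\oplus[c]\xi$ takes $u_i$ to
$\sigma_i(\alpha)u_i$ modulo $T^e$. For $\phi\in\calW$ one has, in
$\calA/T^e$,
\begin{equation}\label{E:action mod}
\gamma\bigl(\phi(z)u^a\bigr)=\chi_a(\alpha)^{-1}\psi(bz)\,\phi(\alpha z+c)\,u^a,
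\qquad\chi_a=\kappa\prod_i\sigma_i^{-a_i}.
\end{equation}
\end{lemma}

\begin{proof}
Put $g_1(z)=p^{-1}\log(1+pcz)-cz$ and $g_2(z)=\alpha z/(1+pcz)-\alpha z$.
The transform of $\gamma\mu$ is
\[
\kappa(\alpha)^{-1}[b]_X\int[g_1(z)]_\xi\,[g_2(z)]_X\,
[z]_{[\alpha]X\oplus[c]\xi}\,d\mu .
\]
The Mahler expansion
$[g_1(z)]_\xi[g_2(z)]_X=\sum_m\Psi_m(X)\binom zm$ gives \eqref{E:action}
for measures, with $\Psi_0=1$.

We claim that $v(\Psi_m)\geq h|m|/2$ on the polydisc $\{v(X_i)\geq1\}$.
The functions of $z$ whose Mahler coefficients satisfy this bound form a
closed subring of the continuous functions. The coefficient of $z^n$ in
$g_1$ or $g_2$ has $p$-adic valuation at least $n/2$. So each coordinate
of $g_1$ or $g_2$ is $\sum_{m\neq0}\beta_m\binom zm$ with
$v_p(\beta_m)\geq|m|/2$. If $v(A)\geq1$, then $A_m=(1+A)^{\beta_m}-1$ has
valuation at least $h\,v_p(\beta_m)\geq h|m|/2$, because $v(p)\geq h$.
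The coefficient of $A_m^n$ in $(1+A_m)^{\binom zm}$ is an integer-valued
polynomial of degree $n|m|$. Hence each such factor lies in the subring,
and the claim follows.

The substitution takes $y_i$ to $\sigma_i(\alpha)y_i+\sigma_i(c)$ modulo
$T^h$. It therefore preserves $Z$, and takes $u_i$ to
$\sigma_i(\alpha)u_i$ modulo $T^{h-e}$. The components of $Z$ have radius
$|T|^{e+1}$ in the coordinates $X$, so $T^{(e+1)|m|}\partial_m$ preserves
$\calA$. As $h/2-(e+1)\geq e$, the $m$-th term has the asserted size.
Polynomials are dense in $\calA[1/T]$, so \eqref{E:action} defines an
action on $\calA$. Its term $m=0$ gives \eqref{E:action mod}.
\end{proof}

Put $E=S(\calA)=\calA^t$ and $E'=\calB^t\subset E$. The weights of the
basis vectors of $E$ are the Hodge slopes $w_n$. By \eqref{E:action mod},
$E/T^e$ is the direct sum of the $\mathbf T$-modules $E_a=S(\calW u^a)$.

\begin{prop}\label{P:U}
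The ring $\calB$ is stable under $I$, and $U$ is a $\mathbf T$-linear
isomorphism $E\to E'=S(\calB)$. The slopes of $U$ on $E[1/T]$ are those of
$\kappa$. If $f\in E_a$ is given by $f(g)=\phi_gu^a$, then in $E'/T^e$ one
has
\begin{equation}\label{E:U mod}
(Uf)(g)=(-\nu u')^a\sum_{b\in\calO/p}\phi_{g\delta_b}(0)\,[b]_X .
\end{equation}
\end{prop}

\begin{proof}
We have $\delta_bf=[b]_X\cdot[p]^*f$. By \eqref{E:relation} and the
inequality $v(p)\geq p$, we get
$[p]^*y_i\equiv\nu_iT^eu_i'\pmod{T^{h-1}\calB}$. Hence
\begin{equation}\label{E:pullback}
[p]^*y_i\equiv0,\qquad[p]^*u_i\equiv-\nu_iu_i'\pmod{T^e\calB}.
\end{equation}
So $\delta$ maps $\calA$ into $\calB$ through the factor $\calA_0$, and
\eqref{E:U mod} holds. The map $\bigoplus_b\calA_0\to\calB$ given by the
$\delta_b$ is an isomorphism modulo $T^e$, and so is an isomorphism.

Let $I_2\subset I$ be the stabilizer of $Z_0$, defined by $p\mid c$. Then
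$J=\delta I_2\delta^{-1}$ is the group of matrices in $\calK$ that are
diagonal modulo $p$. We have $\calA=\Ind_{I_2}^I\calA_0$, and we have just
shown that $\calB=\Ind_J^I(\delta\calA_0)$. Thus $E$ is the space of
$I_2$-equivariant functions $Y\to\calA_0$, and $E'$ is the space of
$J$-equivariant functions $Y\to\delta\calA_0$. In these terms $U$ sends
$f$ to $g\mapsto\delta f(g\delta)$, which is an isomorphism.

Finally, the inclusion $E'[1/T]\to E[1/T]$ is compact, so $U$ has the same
Fredholm series on these two spaces. On the first, this is the series
that defines the slopes of $\kappa$.
\end{proof}

\subsection{Numerology of slopes}\label{SS:numerology}

Writing $r_+=\max(r,0)$, we encode the Hodge and Newton polygons by the
convex functions
\[
\Hod(s)=\sum_n(s-w_n)_+,\qquad\New(s)=\sum_n(s-s_n)_+ .
\]
The slopes are determined by the values of $\New$ at rational numbers.

Given $s\in\QQ$, we adjoin to $L$ an element $T^s$, and then a
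transcendental unit $\vartheta$ with the Gauss valuation, and complete.
We extend scalars to this discretely valued field without changing
notation. Put
\[
\lambda=\vartheta T^s,\qquad Q_s=(E'+T^sE)/(U-\lambda)E .
\]
Lengths are normalized so that the quotient of the valuation ring by $T$
has length $1$. The \emph{elementary divisors} of a module of finite
length are the lengths of its cyclic summands, and its \emph{exponent} is
the largest of them.

\begin{lemma}\label{L:length}
One has $\len Q_s=\Hod(s)-\New(s)$. The same holds for any bounded
operator $E\to E'$ in place of $U$.
\end{lemma}

\begin{proof}
Clearly $\len((E'+T^sE)/\lambda E)=\Hod(s)$. If $A$ is compact and
$\det(1-A)\neq0$, then the lattices $E$ and $(1-A)E$ are commensurable,
with relative length $v(\det(1-A))$; this is seen by approximating $A$ by
operators of finite rank. Take $A=U/\lambda$. The residue of $\vartheta$
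is transcendental, so $v(\det(1-A))=-\New(s)$.
\end{proof}

Let $\Phi$ be the matrix of $U\colon E\to E'$, where $E'$ has the basis
obtained by multiplying each basis vector of $E$ of weight $w$ by $T^w$.
Then $Q_s$ is the cokernel of
\begin{equation}\label{E:presentation}
\operatorname{diag}\bigl(T^{(w_n-s)_+}\bigr)\Phi
-\vartheta\operatorname{diag}\bigl(T^{(s-w_n)_+}\bigr).
\end{equation}
In particular, $Q_s/T^r$ depends only on $\Phi$ modulo $T^r$.

\section{Newton slopes and Hodge slopes}\label{S:weyl}

In this section we show that $\len Q_s=O(s^{d-1})$, whereas $\Hod(s)$ has
order $s^{d+1}$. The first two subsections are local at $\gp$. The third
uses Galois representations, and the last combines the two inputs.

For $n\in\ZZ$, we consider the $\mathbf T$-stable submodules of $E$
\[
\calL_n=\{f\in E\mid T^nf\in E'\},\qquad
\calH_n=\{f\in E\mid Uf\in T^nE\}=U^{-1}(T^n\calL_n).
\]
The first contains the basis vectors of weight at most $n$.

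\subsection{Local arguments: a Casimir operator}

Let $\calR=\FF_p[\vep,z_1,z_2,\eta]/(\vep^e)$, where
$\eta=(z_1-z_2)^{-1}$. Fix $0\leq r\leq h$, and put
\[
W=\frac{(z_1-z_2)^p-z_1^p+z_2^p}{p},\qquad
\theta=\eta^{-r}\exp(\vep\eta^pW)\in\calR^\times .
\]
An element of $\calR$ is a Laurent polynomial in $\eta$ over
$\FF_p[\vep,z_2]/(\vep^e)$, and also over $\FF_p[\vep,z_1]/(\vep^e)$. For
$0\leq n\leq h$, let $\calR_n$ (resp.\ $\calR_n'$) consist of the elements
whose first (resp.\ second) expansion involves only powers $\eta^{j+pl}$
with $0\leq j\leq n$ and $1\leq l\leq e+2$.

\begin{lemma}\label{L:casimir}
Let $f=\eta^{3p+j}z_2^{j'}$ with $0\leq j,j'\leq h$. Then
$\vep f=\sum_{n=0}^hf_n$ with $f_n\in\calR_n$ and
$\theta f_n\in\calR'_{h-n}$.
\end{lemma}

\begin{proof}
Let $\partial_{z_1},\partial_{z_2}$ be the partial derivatives in the
variables $z_1,z_2$. Then
\[
\theta^{-1}\partial_{z_1}\theta=(r+\vep)\eta-\vep\eta^pz_1^h,\qquad
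\theta^{-1}\partial_{z_2}\theta=-(r+\vep)\eta+\vep\eta^pz_2^h .
\]
Define an operator $\Omega$ on $\calR$ by
$\Omega\phi=\eta^{-2}\theta^{-1}\partial_{z_2}(\theta\,\partial_{z_1}\phi)$,
and put $\Omega'=\theta\Omega\theta^{-1}$. For $j\in\ZZ$ and a polynomial
$g$ in one variable, one computes
\begin{align*}
\Omega\bigl(\eta^jg(z_2)\bigr)
&=-j(j+1-r-\vep)\,\eta^jg-j\,\eta^{j-1}\bigl(g'+\vep\eta^pz_2^hg\bigr),\\
\Omega'\bigl(\eta^jg(z_1)\bigr)
&=-(j+1)(j+r+\vep)\,\eta^jg+j\,\eta^{j-1}\bigl(g'+\vep\eta^pz_1^hg\bigr).
\end{align*}
In either expansion, consider the span of the $\vep^i\eta^jg$ with
$p\leq j<p(i+4)$. The first span contains $f$ and is stable under
$\Omega$. The second contains $\theta f$, since $z_2=z_1-\eta^{-1}$, and is
stable under $\Omega'$. These spans lie in $\calR_h$ and $\calR_h'$,
respectively.

Filter each span by the residue of $j$ in $\{0,\dots,h\}$. The formulas
show that the operators preserve these increasing filtrations. On the
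$n$-th graded piece, $\Omega$ acts by
\[
c_n=-n(n+1-r-\vep).
\]
On the $(h-n)$-th graded piece we have $j\equiv-1-n\pmod p$, so $\Omega'$
acts by the same scalar $c_n$. Put
$\Pi_n=\prod_{n'\neq n}(\Omega-c_{n'})$. The factors with $n'>n$ show that
$\Pi_nf\in\calR_n$. Those with $n'<n$ show that
$\theta\Pi_nf\in\calR'_{h-n}$.

Now $c_n-c_{n'}=-(n-n')(n+n'+1-r-\vep)$. For fixed $n$, at most one of
these differences with $n'\neq n$ fails to be a unit of
$\FF_p[\![\vep]\!]$, and that one is a unit times $\vep$. So
$D_n=\prod_{n'\neq n}(c_n-c_{n'})$ divides $\vep$. Lagrange interpolation
gives $\vep=\sum_n(\vep/D_n)\Pi_n$, and we take $f_n=(\vep/D_n)\Pi_nf$.
\end{proof}

\subsection{Local arguments: two filtrations}

The \emph{degree} of a function $\FF_q\to R$ is its degree as a polynomial
function on the $\FF_p$-vector space $\FF_q$. The functions of degree at
most $n$ are spanned by the $y^m\in\calW$ with $|m|\leq n$. For instance,
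$\psi$ has degree less than $e$. Put
\[
C=d(e+2)+e .
\]

\begin{lemma}\label{L:vertex}
Let $\chi\colon(\calO/p^2)^\times\to R^\times$ be a character with
$\chi(1+pz)^2=\psi(z)$. Let $V_\chi$ be the module of functions
$\vphi\colon\calK\to R$ such that
$\vphi(g\gamma)=\chi(\gamma_{11}/\gamma_{22})\vphi(g)$ for $\gamma\in J$.
For each $\vphi\in V_\chi$ one can write
$T^d\vphi=\sum_{n=0}^{dh}\vphi_n$, with $\vphi_n\in V_\chi$, such that for
all $g\in\calK$,
\[
\deg\bigl(c\mapsto\vphi_n(g\bar n(c))\bigr)\leq n+C,\qquad
\deg\bigl(b\mapsto\vphi_n(gn(b))\bigr)\leq dh-n+C .
\]
\end{lemma}

\begin{proof}
The columns identify $\calK/J$ with the set of pairs of distinct points of
$\mathbf P^1(\FF_q)$. The assertion is linear in $\vphi$ and invariant
under left translation. So we may work with functions supported on the
cosets of the matrices
$g(z_1,z_2)=\mat{\tilde z_1}{\tilde z_2}11$, where $z_1\neq z_2$ lie in
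$\FF_q$ and the tilde denotes the Teichm\"uller lift. Such a function is
determined by either of
\[
\vphi^\pm(z_1,z_2)=\chi(\tilde z_1-\tilde z_2)^{\pm1}\vphi(g(z_1,z_2)),
\]
and $\vphi^-$ can be prescribed arbitrarily.

We first express the two degrees through $\vphi^\pm$. If $1+c$ is a unit,
then for a suitable lift of $c$ from $\FF_q$ we have
\[
g(z_1,z_2)\bar n(c)=g(z_1',z_2)\mat{1+c}001,\qquad
\tilde z_1'-\tilde z_2=(\tilde z_1-\tilde z_2)/(1+c).
\]
Thus $\vphi(g(z_1,z_2)\bar n(c))=
\chi(\tilde z_1-\tilde z_2)\vphi^-(z_1',z_2)$, and passing from $z_1$ to
$z_1'$ multiplies $\eta=(z_1-z_2)^{-1}$ by $1+c$. If $1+c\equiv0$, the
value is $0$. So the degree in $c$ is the degree of $\vphi^-$ as a
function of $\eta$, for fixed $z_2$, extended by zero at $\eta=0$. In the
same way, the degree of $b\mapsto\vphi(g(z_1,z_2)n(b))$ is that of
$\vphi^+$ as a function of $\eta$ for fixed $z_1$. Replacing $g$ by
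$g\gamma$ with $\gamma\in J$ rescales the variable and multiplies the
function by a constant and by $\psi$ of a linear function. This raises
the degree by less than $e$. Every right coset of $\bar n(\calO)$ or
$n(\calO)$ meeting the support is covered by these cases.

Next we compute $\vphi^+/\vphi^-$. By the addition law for Witt vectors,
\[
\tilde z_1-\tilde z_2\equiv\widetilde{z_1-z_2}\cdot
\bigl(1-p\,\eta\,W(z_1,z_2)^{1/p}\bigr)\pmod{p^2}.
\]
Write $\chi(\tilde z)^2=z^{\sum r_ip^i}$ with $0\leq r_i\leq h$. For
$f\in\calR$, let $f^{(i)}$ be the $R$-valued function obtained by
substituting $(-T_{i+1},z_1^{p^i},z_2^{p^i})$ for $(\vep,z_1,z_2)$. The
formula for $\psi$ gives
\[
\chi(\tilde z_1-\tilde z_2)^2=\prod_{i=0}^{d-1}\theta_i^{(i)},
\]
where $\theta_i$ is the element $\theta$ formed with $r=r_i$.

The products $\prod_if_i^{(i)}$, with each $f_i$ a monomial as in
Lemma~\ref{L:casimir}, span all functions of
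$(\eta,z_2)\in\FF_q^\times\times\FF_q$. We may therefore take $\vphi^-$ to
be such a product. Apply Lemma~\ref{L:casimir} to each $f_i$ and multiply
out. This writes $\prod_i(-T_i)\cdot\vphi^-$, which is a unit times
$T^d\vphi^-$, as a sum of terms indexed by $(n_i)\in\{0,\dots,h\}^d$. For
$l\geq1$, the function $\eta^{(j+pl)p^i}$ vanishes at $0$ and has degree at
most $j+l$. So a term with $\sum n_i=n$ has degree at most $n+d(e+2)$ for
fixed $z_2$. Its product with $\prod\theta_i^{(i)}$ has degree at most
$dh-n+d(e+2)$ for fixed $z_1$. Grouping the terms according to $n$ proves
the lemma.
\end{proof}

\begin{prop}\label{P:span}
For every integer $s$, one has
$T^dE\subseteq\calL_{s+C}+\calH_{s-C}+T^eE$.
\end{prop}

\begin{proof}
It suffices to treat $f\in E_a$. Write $f(g)=\phi_gu^a$, and put
$\vphi(g)=\phi_{g\delta}(0)$. By \eqref{E:action mod}, this identifies
$E_a$ with the functions on $Y$ that transform under $J$ by
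$\chi_a\bmod T^e$, a character as in Lemma~\ref{L:vertex}. By
\eqref{E:action mod} and \eqref{E:U mod},
\[
\phi_g(z)=\vphi\bigl(g\delta^{-1}\bar n(-z)\bigr),\qquad
(Uf)(g)=(-\nu u')^a\sum_b\vphi(gn(b))\,[b]_X .
\]
Apply Lemma~\ref{L:vertex} on each $\calK$-orbit in $Y$, and let
$T^df=\sum f_n$ be the resulting decomposition.

By the first formula, $f_n$ is a combination of basis vectors of weight at
most $h|a|+n+C$. So $f_n\in\calL_{s+C}+T^eE$ if $h|a|+n\leq s$.

The coefficient of $X^m$ in $[b]_X\in\calW'$ has degree $|m|$ in $b$, and a
function of degree less than $dh$ sums to zero over $\FF_q$. By the second
formula, $Uf_n$ is therefore a combination, modulo $T^eE'$, of the
$x^mu'^a$ with $|m|\geq n-C$. These lie in $T^{h|a|+n-C}E$. As $U$ maps $E$
isomorphically onto $E'$, we get $f_n\in\calH_{s-C}+T^eE$ if
$h|a|+n\geq s$.
\end{proof}

\subsection{Global arguments: gaps between Hodge slopes}

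A character $\omega\colon\FF_q^\times\to k^\times$ defines a character
$\gamma\mapsto\omega(\alpha)$ of $I$. Let $\gm$ run through the maximal
ideals of $\mathbf T\otimes W(k)$ that occur in some $S(k(\omega))$. There
are at most $(q-1)t$ of them, and we enlarge $k$ to be their residue
field.

Modulo $T$, the modules $E_a$ fall into finitely many isomorphism classes,
and each is a successive extension of modules
$S(k(\omega))\otimes_k\calO_L/T$. So some element of
$\mathbf T\otimes W(k)$ acts on $E/T$ as the projector onto the $\gm$-part.
Its $p^n$-th powers converge on $E$, and likewise on $E'$, to an
idempotent commuting with $U$ and $\mathbf T$. We obtain
$E=\bigoplus_\gm E_\gm$, compatibly with $E'$, $\calL_n$, $\calH_n$ and
$Q_s$.

\begin{lemma}\label{L:weights}
Each $\gm$ occurs in $S(k(\omega))$ for at most $B=2^{2d+1}+2$ characters
$\omega$.
\end{lemma}

\begin{proof}
We discard the two characters with $\omega^2=1$. For any other $\omega$ for
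which $\gm$ occurs, the Deligne--Serre lemma lifts $\gm$ to an eigenform
with coefficients in the Teichm\"uller lift $\tilde\omega$. Its
automorphic representation is, at $\gp$, a principal series of inertial
type $\tilde\omega\oplus\tilde\omega^{-1}$. It therefore corresponds to a
Hilbert cusp form of parallel weight two. The associated Galois
representation is potentially Barsotti--Tate of this type at $\gp$
\cite{Sk}. The semisimplified reduction $\bar r$ of its restriction to the
decomposition group depends only on $\gm$. After extending scalars,
$\bar r$ is the reduction of a stable lattice.

We use the following known fact, valid for $p>2$. If $\bar r$ has a
potentially Barsotti--Tate lift of type
$\tilde\omega\oplus\tilde\omega^{-1}$, then some constituent of the
principal series $\Ind(\omega\otimes\omega^{-1})$ of $\GL_2(\FF_q)$ lies in
the set $W(\bar r)$ of Serre weights defined in \cite{BDJ}. Indeed,
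\cite[Theorem~A]{GK} gives a constituent for which $\bar r$ has a
crystalline lift of the corresponding Hodge type, and by the main local
theorem of \cite{GLS} such a weight lies in $W(\bar r)$.

The recipe of \cite[\S3]{BDJ} gives at most two weights for each subset of
$\ZZ/d$, so $\#W(\bar r)\leq2^{d+1}$. The projective cover $P$ of a Serre
weight has dimension at most $2^dq$ (see \cite{Hu}). By Frobenius
reciprocity, the multiplicities of that weight in all principal series add
up to $\dim P/q\leq2^d$. The lemma follows.
\end{proof}

Put $\Gr_n=\calL_n/(\calL_{n-1}+T\calL_{n+1})$. It is free over $\calO_L/T$
on the basis vectors of weight $n$. We call $n$ a \emph{Hodge slope of
$\gm$}, with multiplicity the rank of $\Gr_{n,\gm}$. We call an integer $s$
\emph{clear for $\gm$} if no Hodge slope of $\gm$ is within distance $C+e$
of $s$.

\begin{lemma}\label{L:clear}
Suppose that
\begin{equation}\label{E:p large}
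h>(d+1)B+2(C+e)\bigl((d+1)B+1\bigr).
\end{equation}
Then each interval $[hl,h(l+1))$, with $l\in\ZZ_{\geq0}$, contains an
integer that is clear for $\gm$.
\end{lemma}

\begin{proof}
By \eqref{E:action mod}, $\Gr_n$ is the sum, over the $(a,m)$ with
$h|a|+|m|=n$, of the modules $S(k(\omega))\otimes\calO_L/T$, where $\omega$
is the reduction of $\kappa^{-1}\prod\sigma_i^{a_i+m_i}$. Restrict $\omega$
to $\FF_p^\times$. By Lemma~\ref{L:weights}, if $\gm$ occurs in this summand
then $|a|+|m|\equiv|a|+n$ lies in one of $B$ fixed classes modulo $h$. For
$n\in[hl,h(l+1))$ we have $l-d\leq|a|\leq l$. So this interval contains at
most $(d+1)B$ distinct Hodge slopes of $\gm$. By \eqref{E:p large}, it
contains $2(C+e)+1$ consecutive integers none of which is a Hodge slope of
$\gm$.
\end{proof}

\emph{From now on we assume \eqref{E:p large}.} For $d=2$ we have $B=34$
and $C+e=16$, so it holds when $p>3400$.

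\subsection{An upper bound for the Newton polygon}

In this subsection, implied constants depend only on $p$, $d$ and $t$.

\begin{lemma}\label{L:killed}
If $s\geq0$ is clear for $\gm$, then $T^dQ_{s,\gm}=0$ and
$\len Q_{s,\gm}=O((s+1)^{d-1})$.
\end{lemma}

\begin{proof}
For $f\in E$, let $[f]\in Q_s$ be the common class of $Uf$ and $\lambda f$.
The map $f\mapsto[f]$ is surjective. For every integer $i\geq0$, it sends
$\calL_{s-i}$ and $\calH_{s+i}$ into $T^iQ_s$. A basis vector $y^mu^a$ lies
in $\calL_{s-1}$ if $h|a|+dh<s$. By \eqref{E:U mod}, it lies in
$\calH_{s+1}+TE$ if $h|a|>s$. So $Q_s$ has $O((s+1)^{d-1})$ generators, and
it remains to prove the first claim.

We work in $\gm$-parts. If $|n-s|\leq C+e$, then $\Gr_{n,\gm}=0$, whence
\[
\calL_n=\calL_{n-1}+T\calL_{n+1},\qquad
\calH_n=T\calH_{n-1}+\calH_{n+1};
\]
the second equality follows from the first by applying $U^{-1}T^n$.
Substitute the first equality repeatedly, starting from $n=s+C$, and stop
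at a term once it has index $s-e$ or is divisible by $T^e$. All indices
that occur are within $C+e$ of $s$. This gives
$\calL_{s+C}\subseteq\calL_{s-e}+T^eE$. Similarly
$\calH_{s-C}\subseteq\calH_{s+e}+T^eE$. By Proposition~\ref{P:span},
\[
T^dE_\gm\subseteq\calL_{s-e}+\calH_{s+e}+T^eE .
\]
Hence $T^dQ_{s,\gm}\subseteq T^{d+1}Q_{s,\gm}$, and Nakayama's lemma
applies.
\end{proof}

\begin{prop}\label{P:bound}
There is a constant $C_0=C_0(p,d,t)$ such that, for every boundary weight
and all real $s\geq0$,
\[
0\leq\Hod(s)-\New(s)\leq C_0(s+1)^{d-1}.
\]
\end{prop}

\begin{proof}
The first inequality follows from Lemma~\ref{L:length}. Form $\Hod_\gm$ and
$\New_\gm$ from the Hodge slopes of $\gm$ and the slopes of $U$ on $E_\gm$;
their sums over $\gm$ are $\Hod$ and $\New$. For an integer $s$, the module
$(E'+T^sE)/T^sE$ is filtered with graded pieces $\calL_n/T\calL_{n+1}$ for
$0\leq n<s$. The $n$-th piece is in turn an extension of
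$\Gr_0,\dots,\Gr_n$. So the $\gm$-part has length $\Hod_\gm(s)$, and the
proof of Lemma~\ref{L:length} gives
\[
\Hod_\gm(s)-\New_\gm(s)=\len Q_{s,\gm}\geq0\qquad(s\in\ZZ).
\]

Now let $s$ be real; we may assume $s\geq2h$. Choose an integer
$s'\in[s-2h,s]$ that is clear for $\gm$. By convexity and
Lemma~\ref{L:killed},
\begin{align*}
\New_\gm(s)&\geq\New_\gm(s')+(s-s')\bigl(\New_\gm(s')-\New_\gm(s'-1)\bigr)\\
&\geq\Hod_\gm(s')+(s-s')\bigl(\Hod_\gm(s')-\Hod_\gm(s'-1)\bigr)-O(s^{d-1}).
\end{align*}
There are $O(s^{d-1})$ Hodge slopes in $[s',s]$, so the last line is
$\Hod_\gm(s)-O(s^{d-1})$. Summing over $\gm$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Away from a discrete set, the derivative of $\Hod-\New$ at $s$ is
$\#\{i\mid w_i<s\}-\#\{i\mid s_i<s\}$. Suppose that $s_n>w_n+c$ with $c$
large. The derivative is then nonnegative on $(w_n,w_n+c)$. On the second
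half of this interval it is at least the number of Hodge slopes in the
first half, which is $\gg c(w_n+c)^{d-1}$. So $\Hod-\New$ increases by
$\gg c^2(w_n+c)^{d-1}$, and Proposition~\ref{P:bound} bounds $c$. If
$s_n<w_n-c$, then in the same way $\Hod-\New$ decreases by
$\gg c^2w_n^{d-1}$ on $(w_n-c,w_n)$, and again $c$ is bounded.
\end{proof}

\section{Periodicity in degree two}\label{S:period}

In this section $d=2$. In the first two subsections we work with a
boundary weight $\bar\kappa$ over $L=k(\!(T)\!)$, and bound the exponent of
$Q_s$ independently of $s$. The last subsection deduces
Theorem~\ref{T:A}.

\subsection{Periodic approximations}

Fix $j\geq0$, and put $P=P_j=p^j(q-1)$. For $l\in\ZZ_{\geq0}^2$, let
$u^{Pl}$ act on $E=\calA^t$, and $u'^{Pl}$ on $E'=\calB^t$, by
multiplication in each coordinate.

\begin{lemma}\label{L:commute}
For $f\in E$, one has
$U(u^{Pl}f)\equiv(\nu u')^{Pl}\,Uf\pmod{T^{p^j}E'}$.
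\end{lemma}

\begin{proof}
Each entry of $U$, as a $t\times t$ matrix of operators, is a sum of
operators $\delta_b\gamma$ with $\gamma\in I$. By induction on $|l|$, it
suffices to commute these with $u_i^P$.

We are in characteristic $p$, and $u_i^P$ is a $p^j$-th power. So it
commutes with $\partial_m$ for $|m|<p^j$. The other terms of
\eqref{E:action} vanish modulo $T^{p^j}$. The substitution in
\eqref{E:action} fixes $u_i^{q-1}$ modulo $T$, and hence fixes $u_i^P$
modulo $T^{p^j}$. Thus $\gamma$ commutes with $u_i^P$ modulo $T^{p^j}$.
Similarly, \eqref{E:pullback} gives
$[p]^*u_i^P\equiv(\nu_iu_i')^P\pmod{T^{p^j}\calB}$.
\end{proof}

Let $E^\square\subset E$ and $E'^\square\subset E'$ be spanned by the basis
vectors with $0\leq a_0,a_1<P$. They have rank $tqP^2$, and the weights
occurring in them range from $0$ to $2hP$. Let
$A_j\colon E^\square\to E'^\square$ be $U$ followed by the coordinate
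projection. It is an isomorphism, since modulo $T$ the isomorphism $U$
respects the grading by $a$. Define $U_j\colon E\to E'$ by
\[
U_j(u^{Pl}f)=(\nu u')^{Pl}\,Uf\qquad(f\in E^\square),
\]
and let $Q_{s,j}$ be formed from $U_j$ as $Q_s$ is from $U$. By
Lemma~\ref{L:commute},
\begin{equation}\label{E:congruent}
Q_{s,j}/T^{p^j}=Q_s/T^{p^j}.
\end{equation}

The operator $U_j$ maps $u^{Pl}E^\square$ into the closed span of the
$u^{Pl'}E^\square$ with $l'\geq l$ in both coordinates. Its diagonal blocks
are $\nu^{Pl}T^{hP|l|}A_j$. Therefore
\begin{equation}\label{E:periodic}
\text{the slopes of $U_j$ are $s+hP|l|$, for $s$ a slope of $A_j$ and
$l\in\ZZ_{\geq0}^2$.}
\end{equation}
For $s\in\QQ$, put
$Q_{s,j}^\square=(E'^\square+T^sE^\square)/(A_j-\vartheta T^s)E^\square$.

\begin{lemma}\label{L:layers}
The module $Q_{s,j}^\square$ vanishes unless $0\leq s\leq2hP$. The module
$Q_{s,j}$ has a finite filtration whose $n$-th graded piece, for $n\geq0$,
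has the same elementary divisors as $(Q_{s-hPn,j}^\square)^{\oplus(n+1)}$.
At most three graded pieces are nonzero.
\end{lemma}

\begin{proof}
If $s<0$, the map $A_j-\vartheta T^s\colon E^\square\to T^sE^\square$ is
congruent to the isomorphism $-\vartheta T^s$. If $s>2hP$, its target is
$E'^\square$, and it is congruent to the isomorphism $A_j$. This proves the
first claim.

Filter $E$ and $E'+T^sE$ by the condition $|l|\geq n$. The map
$U_j-\lambda$ preserves the filtrations. It is an isomorphism on the $n$-th
step once $hPn>s$. It is injective on each graded piece, because
$\vartheta$ is transcendental. So its cokernel is filtered by the cokernels
of the diagonal blocks. There are $n+1$ blocks with $|l|=n$. The unit
$\nu^{Pl}$ does not affect their elementary divisors, as it is absorbed by
the automorphism $\vartheta\mapsto\nu^{Pl}\vartheta$ of the coefficient
field. The last claim follows from the first.
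\end{proof}

\subsection{Counting over all scales}

\begin{prop}\label{P:exponent}
Let $j_0$ be an integer greater than $3p(q-1)C_0$. Then for every
$s\in\QQ$, the exponent of $Q_s$ is less than $p^{j_0}$.
\end{prop}

\begin{proof}
Suppose that some $Q_s$ has exponent at least $p^{j_0}$, and let
$0\leq j\leq j_0$. By \eqref{E:congruent}, $Q_{s,j}$ has exponent at least
$p^j$. By Lemma~\ref{L:layers}, there is $s^{(j)}\in[0,2hP_j]$, congruent to
$s$ modulo $hP_j$, such that $Q^\square_{s^{(j)},j}$ has exponent at least
$p^j/3$.

Now take $s'\equiv s\pmod{hP_{j_0}}$ with $s'$ large, and let $\mu(r)$ be
the number of elementary divisors of $Q_{s'}$ that are at least $r$. By
Lemma~\ref{L:layers}, $Q_{s',j}$ has a subquotient that is a sum of
$(s'-s^{(j)})/(hP_j)+1$ modules of exponent at least $p^j/3$. The number of
elementary divisors that are at least a given number cannot increase on
passing to a subquotient. Using \eqref{E:congruent} at $s'$, we obtain
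\[
\mu(p^j/3)\geq\frac{s'}{hP_j}-1\qquad(0\leq j\leq j_0).
\]
Consequently,
\[
\len Q_{s'}=\int_0^\infty\mu(r)\,dr
\geq\sum_{j=1}^{j_0}\frac{p^j-p^{j-1}}3\Bigl(\frac{s'}{hp^j(q-1)}-1\Bigr)
\geq\frac{j_0\,s'}{3p(q-1)}-p^{j_0}.
\]
On the other hand, $\len Q_{s'}\leq C_0(s'+1)$ by Lemma~\ref{L:length} and
Proposition~\ref{P:bound}. Letting $s'\to\infty$ contradicts the choice of
$j_0$.
\end{proof}

\begin{remark}
In degree $d$, the scale $j$ contributes about $p^j(s'/p^j)^{d-1}$ to the
length. The sum over $j$ diverges only for $d\leq2$. This is why the
argument gives no periodicity in higher degree.
\end{remark}

\subsection{Main result}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Fix $j_0$ as in Proposition~\ref{P:exponent}, depending only on $p$ and
$t$. Put $r=p^{j_0}$ and $M=P_{j_0}$. If a module $Q$ has finite length and
$Q/T^r$ has exponent less than $r$, then $Q=Q/T^r$. So \eqref{E:congruent}
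shows that $Q_s$ and $Q_{s,j_0}$ have the same length for all $s\in\QQ$. By
Lemma~\ref{L:length}, $U$ and $U_{j_0}$ have the same slopes. By
\eqref{E:periodic}, the first assertion holds with $\Sigma$ the multiset of
slopes of $A_{j_0}$.

Next let $\kappa\equiv\bar\kappa\pmod{T^N}$, with $v(p)\geq N$. We claim that
if $N$ is large in terms of $r$ and $p$, then the matrices $\Phi$ for
$\kappa$ and $\bar\kappa$ agree modulo $T^r$. Modulo $T^r$, only the terms of
\eqref{E:action} with $|m|<r$ contribute. These terms, the maps $\delta_b$,
and the multiplication tables of $\calA$ and $\calB$ are given by universal
expressions over $W(k)$ in $T$, the $(T_i/T)^{\pm1}$, and the values of
$\kappa$. Apart from this, forming them involves only division by a power
of $T$ that is bounded in terms of $r$ and $p$. Since $T_i/T$ is determined
modulo $T^{N-1}$ by $\kappa$ modulo $T^N$, the claim follows.

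By \eqref{E:presentation}, the module $Q_s/T^r$ for $\kappa$ is obtained by
extension of scalars from the one for $\bar\kappa$. It therefore has the
same elementary divisors, all less than $r$. As before, the modules $Q_s$
for the two weights have the same length for all $s$, and so the slopes
agree.
\end{proof}

\section{Hilbert modular forms}\label{S:Hilbert}

The preceding section compares weights of characteristic zero with weights
of characteristic $p$. Here we apply it to classical weights and to
families, and prove Theorem~\ref{T:B}.

For a character $\tau\colon\FF_q^\times\to W(k)^\times$ and
$\beta\in\calO^\times$, define a one-parameter family of weights by
\[
\kappa_{\tau,\beta}(\tilde z_0\exp pz)=\tau(z_0)(1+T)^{\Tr(\beta z)}
\qquad(z_0\in\FF_q^\times,\ z\in\calO).
\]
Its reduction modulo $p$ is a boundary weight, with $\ell_i=\sigma_i(\beta)$.
The parallel direction is $\beta=1$.

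A classical weight has the form $\kappa=\chi\prod\sigma_i^{n_i}$, with
$n_i\geq0$ and $\chi$ of finite order. It corresponds to Hilbert modular
forms of weights $2n_i+2$. If $\chi$ has conductor $p^m$ with $m\geq3$, then
$\chi(\exp pz)=\zeta^{\Tr(\beta z)}$ for a primitive $p^{m-1}$-th root of
unity $\zeta$ and some $\beta\in\calO^\times$. Take $T=\zeta-1$. Then
$v(p)=p^{m-2}(p-1)$, and $\kappa\equiv\kappa_{\tau,\beta}\pmod p$ for some
$\tau$. In particular, $\kappa$ is a boundary weight.

\begin{proof}[Proof of Theorem~\ref{T:B}]
(1) Let $\varpi$ be a uniformizer of $L_0$. If $0<v_p(T)\leq v_p(\varpi)/N$,
where we take $N\geq p$, then Theorem~\ref{T:A} applies to the
specialization of $\kappa$ at $T$. So on this annulus the $p$-adic Newton
polygon is $v_p(T)$ times a fixed polygon. Its distinct slopes $s$ form a
discrete set. Over a closed subannulus, the locus $Z_s$ where
$v_p(U)=s\,v_p(T)$ is therefore an affinoid open in the spectral curve, and
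it is flat with fibers of constant finite degree. It is finite by
\cite[Corollary~4.3]{Bu}, just as in the proof of \cite[Theorem~1.3]{LWX}.

(2) Theorem~\ref{T:A} applies once $p^{m-2}(p-1)\geq N$. The slopes then
depend only on $\kappa_{\tau,\beta}$ modulo $(p,T^N)$. This depends only on
$\tau$ and on $\beta$ modulo $p^{m_0}$, for any $m_0$ with $p^{m_0}\geq N$.

(3) We follow the deduction used for split primes in \cite{JN2}. An
irreducible component of the eigenvariety maps onto an irreducible
component of the spectral variety. The latter is the zero locus of a
nonconstant Fredholm series dividing that of $U$, over a component $\tau$ of
weight space. The families $\kappa_{\tau,\beta}$ give infinitely many curves
through one point of this two-dimensional disc. So the series remains
nonconstant on one of these curves. Over the annulus of part (1), its zero
locus contains an irreducible component of some $Z_s$, and this component
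maps onto the annulus. Take $T=\zeta-1$ with $\zeta$ of large $p$-power
order. We obtain points of weight of finite order and of $p$-adic slope
$s\,v_p(\zeta-1)$, which tends to $0$. Once this slope is less than $1$, the
point is classical of parallel weight two, by the small slope criterion
\cite{Ya}.
\end{proof}

\end{document}
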